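# Matching the $n^{5/2}$ Lower Bound: Optimization of Noisy Approximately Convex Functions in High Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the number of noisy function values needed to minimize a Lipschitz convex function on the unit ball of $\mathbb R^n$ to accuracy $\epsilon$. For $\epsilon\ge n^{-5/12}$ we show that this number is $\min\{n^2\epsilon^{-4},\,n^{5/2}\epsilon^{-2}\}$ up to logarithmic factors. The lower bound is due to Rajaraman and Han, and its second branch had not been attained by any algorithm. Our method runs in polynomial time, uses $\mathcal O^*(n^{2.6}\epsilon^{-2})$ evaluations throughout the regime $n\ge\epsilon^{-2}$, and tolerates a nearly optimal amount of non-convexity.

The method rounds the function at a coarse accuracy, where rounding is affordable, and uses the coarse function itself as the regularizer of an accelerated scheme. The gradients for this scheme come from a Langevin walk driven by the noise of the oracle. The exact complexity for $\epsilon<n^{-5/12}$ remains open.

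## 1 Introduction and Problem Formulation

Let $\mathcal B$ be the Euclidean unit ball of $\mathbb R^n$, and let $f:\mathcal B\to\mathbb R$ be convex and $1$-Lipschitz. We observe $f$ through a measurable, possibly discontinuous, function $F$ with
$$\sup_{x\in\mathcal B}|F(x)-f(x)|\le\delta. \tag{1}$$
A query at $x$ returns $F(x)$ plus fresh centered $1$-sub-Gaussian noise, whose law may depend on $x$. The goal is a random point $\hat x\in\mathcal B$ such that
$$\mathbb E f(\hat x)-\min_{\mathcal B}f\le\epsilon. \tag{2}$$
The case $\delta=0$ is stochastic zeroth-order convex optimization.

For $n\ge\epsilon^{-2}$ we achieve (2) with
$$\mathcal O^*\big(n^{5/2}\epsilon^{-2}+n^2\epsilon^{-16/5}\big) \tag{3}$$
queries (Theorem 4). Here $\mathcal O^*$ suppresses powers of $\log n$. The first term dominates for $\epsilon\ge n^{-5/12}$, and this determines the minimax complexity in that range (Corollary 1). The error $\delta$ may be as large as $\epsilon^2/\sqrt n$, up to logarithms.

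The exponent $5/2$ comes from balancing two costs. Learning the shape of the level set at height $\Delta$ takes about $n^3\Delta^{-2}$ queries. Exploring with that shape, shrunk by $\epsilon/\Delta$, should finish the optimization in about $n^2\Delta^2\epsilon^{-4}$ queries. The two agree at $\Delta=\epsilon n^{1/4}$.

The difficulty is in the second step. Even after rounding, the minimizer may be $\sqrt n$ times farther from the center than a typical point of the level set, as the vertices of a simplex are. Gradient descent pays for this distance. Our method pays for the Gaussian width of the level set, without ever learning the set.

## 2 Prior Work

Belloni et al. (2015) minimized approximately convex functions by simulated annealing and deduced an $\mathcal O^*(n^{7.5}\epsilon^{-2})$ bound for the stochastic problem. The lower bound at the time was $\Omega(n^2\epsilon^{-2})$ (Shamir, 2013). Bubeck et al. (2021) conjectured that $n^3\epsilon^{-2}$ is optimal. That rate follows, up to lower-order terms, from the regret bounds of Lattimore and György (2023) and Fokkema et al. (2024). Bakhtiari et al. (2026) obtained the corresponding regret for adversarial losses.

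For $n\ge\epsilon^{-2}$ the best bound was still the $\mathcal O(n^2\epsilon^{-4})$ of Flaxman et al. (2005). At $\epsilon=n^{-1/2}$ it equals $n^4$, while (3) gives $n^{3.6}$.

Rajaraman and Han (2026) proved the lower bound $\Omega(\min\{n^2\epsilon^{-4},n^{5/2}\epsilon^{-2}\})$. The balance between learning a shape and exploiting it comes from their work, where the shape is a hidden linear tube. Risteski and Li (2016) showed that polynomially many queries cannot tolerate errors beyond $\max\{\epsilon^2/\sqrt n,\epsilon/n\}$, up to logarithms.

We borrow the following tools.

- Rounding from samples along a decreasing sequence of temperatures follows Kalai and Vempala (2006) and Belloni et al. (2015).
- Bounding widths through volumes of projections follows E. Milman (2015).
- The envelope of Section 3 is the local entropy of Chaudhari et al. (2017), who also estimate its gradient by Langevin steps.
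- The outer iteration is accelerated dual averaging (Tseng, 2008), with a potential that averages over future noise as in Rakhlin et al. (2012).
- The multilevel estimate of a minimizer is due to Blanchet and Glynn (2015) and Asi et al. (2021).

## 3 Preliminaries

Throughout, $n$ exceeds a universal constant, $C$ denotes universal constants, and $Z$ is a standard Gaussian vector. We write $\Pi_{\mathcal C}$ for projection onto $\mathcal C$, and $\mathsf d_2$ for the Wasserstein-2 distance. The Gaussian width of a set is $\omega(\mathcal K)=\mathbb E\max_{x\in\mathcal K}\langle Z,x\rangle$. A function is $M$-smooth if its gradient is $M$-Lipschitz.

We first remove the constraint. Let $\psi=0$ on $\mathcal B$, and $\psi(x)=3\|x\|+\|x\|^{-1}-4$ outside $\mathcal B$.

**Lemma 1.** *The function $f\circ\Pi_{\mathcal B}+\psi-\min_{\mathcal B}f$ is convex and $4$-Lipschitz on $\mathbb R^n$.*

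From now on $f$ denotes this extension. Then $f\ge0$, and $f(x^*)=0$ for some $x^*\in\mathcal B$. Also $f(\Pi_{\mathcal B}x)\le f(x)$ and $\|x\|\le1+f(x)/2$. For a positive definite matrix $D$, put
$$f_D(x)=\mathbb Ef(x+DZ)\ge f(x),\qquad m(D)=\min_xf_D(x),\qquad \mathcal L_\Delta=\{f\le\Delta\}.$$
By Jensen's inequality, $f_D$ increases with $D^2$. Convexity and the Lipschitz bound give, for $\theta\in(0,1]$,
$$m(\theta D)\le\theta\, m(D),\qquad m\Big(\sqrt{D^2+D'^2}\Big)\le\min\Big\{\frac{m(2D)+m(2D')}2,\ m(D)+4\|D'\|_{\rm HS}\Big\}. \tag{4}$$

**Definition 1.** For a convex $h\ge0$ and $\eta>0$, the *envelope* of $h$ is $h^\eta(y)=-\log\mathbb Ee^{-h(y+\sqrt\eta Z)}$. We denote by $\pi_y$ the law with density proportional to $\exp(-h(u)-\|u-y\|^2/2\eta)$.

**Lemma 2.** *We have*
$$h^\eta(y)=\min_\nu\big\{\mathbb E_\nu h+{\rm KL}(\nu\,\|\,N(y,\eta I))\big\},\qquad\nabla h^\eta(y)=(y-\mathbb E_{\pi_y}u)/\eta,$$
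*and the minimum is attained at $\pi_y$. The envelope is nonnegative, convex and $1/\eta$-smooth. If $h$ is $\mu$-strongly convex, then $h^\eta$ is $(\eta+1/\mu)^{-1}$-strongly convex.*

We also need three results from convex geometry.

**Lemma 3** (Hargé, 2004). *If $X\sim\pi_y$, then $\mathbb E\varphi(X-\mathbb EX)\le\mathbb E\varphi(\sqrt\eta Z)$ for every convex $\varphi$.*

**Lemma 4** (Bizeul and Klartag, 2025). *Let $X$ be log-concave with covariance $Q^2$. Every gauge $\|\cdot\|_{\mathcal M}$, symmetric or not, satisfies $\mathbb E\|QZ\|_{\mathcal M}\le C\log n\cdot\mathbb E\|X-\mathbb EX\|_{\mathcal M}$.*

**Lemma 5** (Milman–Pisier; see E. Milman, 2015). *Let $v_k$ be the largest volume radius of a $k$-dimensional orthogonal projection of a convex body $\mathcal K$. Then $\omega(\mathcal K)\le C\log n\sum_{k=1}^nv_k/\sqrt k$.*

Lemma 5 is usually stated for symmetric bodies. The general case follows by applying it to $\mathcal K-\mathcal K$ and using the Rogers–Shephard inequality.

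## 4 Sampling from Noisy Function Values via Langevin Steps

### 4.1 A gradient estimate with Gaussian noise

**Definition 2.** Let $\sigma\ge1$, and let $h$ be convex and $\sigma/\sqrt n$-smooth. A *$(\sigma,\beta)$-oracle* for $h$ returns at $u$ a vector $\nabla h(u)+\sigma Z'+\xi$ such that, conditionally on the past,
$$Z'\sim N(0,I),\qquad\|\mathbb E\xi\|\le\beta,\qquad\mathbb E\|\xi\|^2\le2\sigma^2.$$
The vectors $Z'$ and $\xi$ may be dependent, and may be defined on an enlarged probability space.

The non-Gaussian part of the noise is thus smaller than the Gaussian part by a factor of order $\sqrt n$. We obtain this by reducing each observation to one bit. Put $b=\log n$ and $\bar\delta=2\delta+n^{-2}$.

**Lemma 6.** *Let $0\prec A\preceq2I/\sqrt n$, $t\in(0,1]$ and $r\in(0,2]$. The function $h(u)=\frac ntf_{rA}(Au)$ is $8\sqrt n/t$-Lipschitz. Two queries implement a $(\sigma,\beta)$-oracle for it, with*
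$$\sigma=\frac{bn}{tr},\qquad\beta=\frac{\bar\delta n}{tr}.$$
*They also implement such an oracle for $h(u)+\frac n2\|Au\|^2$.*

The next lemma collects standard facts about inexact gradient steps.

**Lemma 7.** *In (a) and (b), let $h$ be $\mu$-strongly convex and $M$-smooth, and let $\tau\le1/M$. Given the past, suppose that $\|\mathbb Ee_i\|\le\beta$ and $\mathbb E\|e_i\|^2\le v$.*

*(a) Let $\mathcal C$ be closed and convex. If $u_{i+1}=\Pi_{\mathcal C}(u_i-\tau\nabla h(u_i)+p_i-\tau e_i)$ and $u'_{i+1}=\Pi_{\mathcal C}(u'_i-\tau\nabla h(u'_i)+p_i)$, then*
$$\mathbb E\|u_N-u'_N\|^2\le e^{-\tau\mu N}\|u_0-u'_0\|^2+\beta^2/\mu^2+\tau v/\mu.$$

*(b) If $u_{i+1}=u_i-\tau(\nabla h(u_i)+e_i)$, then*
$$\mathbb Eh(u_N)-\min h\le e^{-\tau\mu N}(h(u_0)-\min h)+(\beta^2+M\tau v)/2\mu.$$

*(c) Let $h$ be $\sigma$-Lipschitz with a $(\sigma,\beta)$-oracle. Averaged projected gradient descent with $N$ calls minimizes $h$ over a ball of radius $R$ with expected error at most $2R\sigma\sqrt{n/N}+2R\beta$.*

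### 4.2 Mixing time

> **Algorithm 1: Langevin sampler**
>
> **Input:** a $(\sigma,\beta)$-oracle for $h$; a center $y$; parameters $\eta>0$ and $\kappa\ge1$; a bound $L\ge\|\nabla h(y)\|$.
>
> 1. Set $\tau=2/(\kappa\sigma)^2$ and $u=y$.
> 2. Repeat $\lceil(\eta/\tau)\log(\kappa L\sqrt\eta+\kappa\sqrt n)\rceil$ times: obtain the oracle's answer $G$ at $u$, draw a fresh $Z$, and set
> $$u\leftarrow u-\tau\big(G+(u-y)/\eta\big)+\sqrt{2\tau-\tau^2\sigma^2}\,Z.$$
>
> **Output:** $u$.

**Theorem 1** (Sampling). *If $\eta\ge\sqrt n/\sigma$, the law $\hat\pi_y$ of the output satisfies*
$$\mathsf d_2(\hat\pi_y,\pi_y)\le\eta\beta+6(\eta+\sqrt\eta)/\kappa.$$

The cost is $\kappa^2\sigma^2\eta$ queries, up to a logarithm.

## 5 Rounding the Level Sets

In Sections 5 and 6 we fix a working accuracy $\rho$ such that
$$n^{-3/5}\le\rho\le n^{-1/4}\log^{-20}n,\qquad\bar\delta\le\rho^2/\sqrt n. \tag{5}$$
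A level $\Delta\in\{1,\frac12,\frac14,\dots\}$ is *admissible* if $\Delta\ge\Delta_0:=\max\{\rho n^{1/4},\rho^{2/5}\}$. We put
$$\ell=\log^3n,\qquad w=\log^6n,\qquad s=w^2,\qquad\lambda=\Delta^{-2}.$$

**Definition 3.** A positive definite matrix $A$ is a *$\Delta$-rounding* if
$$\text{(R1)}\ \ \frac\Delta{\sqrt n}I\preceq A\preceq\frac2{\sqrt n}I,\qquad\text{(R2)}\ \ m(2A)\le9\Delta,\qquad\text{(R3)}\ \ \omega(A^{-1}\mathcal L_\Delta)\le wn.$$

The matrix $I/\sqrt n$ is a $1$-rounding. Given a rounding at an admissible level, define the *coarse function*
$$\Psi(u)=\frac n\Delta f_A(Au)+\frac n2\|Au\|^2.$$
It is nonnegative and $1/\lambda$-strongly convex. By Lemma 6 and (5), it has a $(\sigma,\beta)$-oracle, and
$$\sigma=bn/\Delta,\qquad\beta\le\rho^2\sqrt n/\Delta\le\min\big\{\log^{-20}n,\ \sqrt{n/\lambda^3}\big\},\qquad\lambda\le\sqrt n. \tag{6}$$

Our sampler is too slow to draw $n$ points from $e^{-\Psi}$ itself. We use instead the measure $\pi_c$ of Definition 1, with $h=\Psi$ and $\eta=s$, around a carefully chosen center $c$.

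> **Algorithm 2: One rounding epoch**
>
> **Input:** a $\Delta$-rounding $A$. All samples come from Algorithm 1 with $h=\Psi$, $\eta=s$ and $\kappa=\log^{15}n$.
>
> 1. Start from $c=0$. Repeat $\lceil6s\lambda^3\log n\rceil$ times: draw $X\sim\hat\pi_c$ and set $c\leftarrow c+(X-c)/(s\lambda^2)$.
> 2. Draw $N=\lceil n\log n\rceil$ pairs of independent samples $X_i,X_i'\sim\hat\pi_c$, and set $\hat\Sigma=\frac1{2N}\sum_i(X_i-X_i')(X_i-X_i')^\top$.
>
> **Output:** $A_+=\big(\ell^{-2}A(\hat\Sigma+I)A+\frac{\Delta^2}{4n}I\big)^{1/2}$.

Although $\pi_c$ sees only a neighborhood of $c$, its covariance controls the entire level set.

**Lemma 8.** *Suppose that $\Psi^s(c)\le\min\Psi^s+n/\lambda$, and let $\Sigma$ be the covariance of $\pi_c$. If $k\ge n/\lambda$ and $T:\mathbb R^n\to\mathbb R^k$ is a surjective linear map with $T\Sigma T^\top\preceq I$, then*
$${\sf vol}(TA^{-1}\mathcal L_\Delta)^{1/k}\le Cn/k.$$

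**Theorem 2** (Rounding). *Let $A$ be a rounding at an admissible level $\Delta$. With probability at least $1-\log^{-3}n$, Algorithm 2 returns a $\Delta/2$-rounding. Its expected number of queries is $\mathcal O^*(n^3\Delta^{-2}+n^2\Delta^{-8})$.*

## 6 Optimization via an Unknown Regularizer

Fix a rounding $A$ at an admissible level $\Delta$. Let $\mathcal C$ be the ball of radius $R=6\sqrt{n\lambda}$ about the origin. A minimizer of $f_{2A}$ has norm at most $5.5$, so its image under $A^{-1}$ lies in $\mathcal C$. Apply Lemma 7(c) to $\frac n\Delta f_{2A}(Au)$ with $N=\lceil\lambda\sigma^2\rceil$. By Markov's inequality, with probability $0.99$ this yields $u_0\in\mathcal C$ such that
$$f_{2A}(Au_0)\le C\Delta. \tag{7}$$
We assume (7) in the rest of the section.

Define the *fine function* and its envelope by
$$V(u)=\frac n\rho f_{(\rho/\Delta)A}(Au),\qquad W=V^{1/\lambda}.$$
By Lemma 6 and (5), $V$ has an oracle with
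$$\sigma_V=bn\Delta/\rho^2,\qquad\beta_V\le\sqrt{n/\lambda}. \tag{8}$$
It suffices to find a point where $V=\mathcal O^*(n)$.

### 6.1 The regularizer and its conjugate

Set
$$\mathcal R(u)=\Psi\Big(\frac{u+u_0}2\Big),\qquad\mathcal R^*(U)=\max_{u\in\mathcal C}\big\{\langle U,u\rangle-\mathcal R(u)\big\},\qquad\Phi_\nu(U)=\mathbb E\,\mathcal R^*(U+\nu Z).$$
The function $\mathcal R$ is $1/(4\lambda)$-strongly convex. Hence $\Phi_\nu$ is convex and $4\lambda$-smooth, and its gradient takes values in $\mathcal C$.

The width bound (R3) enters through the following lemma.

**Lemma 9.** *If $\nu\le1/(4w)$, then $\Phi_\nu(0)\le2n$.*

We do not know $\Phi_\nu$, but its gradient can be estimated at the coarse price.

**Lemma 10.** *For any $U$ and $\nu$, an expected $\mathcal O^*(\lambda^2\sigma^2)$ queries produce a vector $\hat x$ with*
$$\|\mathbb E\hat x-\nabla\Phi_\nu(U)\|^2\le Cn/\lambda,\qquad\mathbb E\|\hat x-\nabla\Phi_\nu(U)\|^2\le Cn.$$

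### 6.2 Optimization guarantee

> **Algorithm 3: Accelerated perturbed leader**
>
> **Parameters:** $\gamma=1/(8w)$, $a_t=\gamma t/\lambda^2$, $\alpha_t=2/(t+1)$, and $\nu_t^2=4\lambda\sum_{t<i\le\lambda}a_i^2$.
>
> Start from $U_0=z_0=0$. For $t=1,\dots,\lambda$:
>
> 1. Compute an estimate $\hat x$ of $\nabla\Phi_{\nu_t}(U_{t-1})$ by Lemma 10. Set $y=(1-\alpha_t)z_{t-1}+\alpha_t\hat x$.
> 2. Draw $X\sim\hat\pi_y$ by Algorithm 1 with $h=V$, $\eta=1/\lambda$ and $\kappa=1$. Set $U_t=U_{t-1}-a_t\lambda(y-X)$.
> 3. Compute an estimate $\hat x^+$ of $\nabla\Phi_{\nu_t}(U_t)$ by Lemma 10. Set $z_t=(1-\alpha_t)z_{t-1}+\alpha_t\hat x^+$.
>
> **Output:** $z_\lambda$.

Step 2 has two useful properties. First, $\lambda(y-X)$ estimates the gradient of a convex function that is exactly $\lambda$-smooth, so $\lambda$ accelerated steps suffice. Second, by Lemma 3 its noise is dominated by a Gaussian, up to a small error. Decreasing $\nu_t$ absorbs this noise at a total cost of $\Phi_{\nu_0}(0)$.

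**Theorem 3.** *The output of Algorithm 3 satisfies $\mathbb EW(z_\lambda)\le Cwn$.*

The queries are spent as follows.

| Task | Repetitions | Queries each | Total |
|---|---|---|---|
| Covariances | $\mathcal O^*(n)$ | $\mathcal O^*(\sigma^2)$ | $\mathcal O^*(n^3\Delta^{-2})$ |
| Centers $c$ | $\mathcal O^*(\lambda^3)$ | $\mathcal O^*(\sigma^2)$ | $\mathcal O^*(n^2\Delta^{-8})$ |
| Gradients of $\Phi_\nu$ | $2\lambda$ | $\mathcal O^*(\lambda^2\sigma^2)$ | $\mathcal O^*(n^2\Delta^{-8})$ |
| Gradients of $W$ | $\lambda$ | $\mathcal O^*(\sigma_V^2/\lambda)$ | $\mathcal O^*(n^2\Delta^2\rho^{-4})$ |

## 7 The Complexity of Stochastic Zeroth Order Optimization

Taking the smallest admissible level gives the main result.

**Theorem 4.** *Let $n^{-1/2}\le\epsilon\le1$ and $\delta\le\epsilon^2/(\sqrt n\log^{41}n)$. There is an algorithm that achieves (2) with polynomially many arithmetic operations and*
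$$\mathcal O^*\Big(\min\big\{n^2\epsilon^{-4},\ \ n^{5/2}\epsilon^{-2}+n^2\epsilon^{-16/5}\big\}\Big)$$
*queries. In particular, $\mathcal O^*(n^{2.6}\epsilon^{-2})$ queries always suffice in this range.*

Rajaraman and Han (2026, Theorem 1.1) show that for large $n$ and $\epsilon$ below a universal constant $\epsilon_0$, achieving (2) requires $\Omega(\min\{n^2\epsilon^{-4},n^{5/2}\epsilon^{-2}\})$ queries. Their bound holds for $\delta=0$ and standard Gaussian noise. Since $n^2\epsilon^{-16/5}\le n^{5/2}\epsilon^{-2}$ exactly when $\epsilon\ge n^{-5/12}$, we obtain the following.

**Corollary 1.** *For $n^{-5/12}\le\epsilon\le\epsilon_0$, the minimax number of queries for (2) is*
$$\min\{n^2\epsilon^{-4},\ n^{5/2}\epsilon^{-2}\}$$
*up to polylogarithmic factors. This holds for every $\delta\le\epsilon^2/(\sqrt n\log^{41}n)$, and in particular for $\delta=0$ and $\delta=\epsilon/n$.*

**Remark 1** (Smaller $\epsilon$). We do not determine the complexity for $\epsilon<n^{-5/12}$, and we make no claim about the limit $\epsilon\to0$ in fixed dimension. The obstacle in our analysis is the term $n^2\Delta^{-8}$. It arises because the gradient of $\Phi_\nu$ is recomputed from scratch at every step, and the centering step has the same cost.

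## Appendix A: Proofs of Section 3

**Proof of Lemma 1.** On $\mathcal B$, the original $f$ is a supremum of affine functions with slopes $\|a\|\le1$. It therefore suffices to treat $\varphi(x)=\langle a,\Pi_{\mathcal B}x\rangle+\psi(x)$, which is linear inside the ball.

At a point of norm $r>1$, consider a direction whose radial and tangential parts have lengths $p$ and $q$. The radial derivative of $\psi$ lies in $[2,3]$, so the second derivative of $\varphi$ in this direction is at least
$$\frac{2p^2}{r^3}-\frac{2pq}{r^2}+\Big(\frac2r-\frac1{r^2}\Big)q^2\ \ge\ \frac1r\Big(\frac pr-q\Big)^2\ \ge\ 0.$$
Across the sphere, the tangential derivatives agree, and the outward derivative jumps from at most $1$ to $2$. Thus $\varphi$ is convex on every line. Its gradient has norm at most $\sqrt{10}$. ∎

**Proof of Lemma 2.** The first formula is the Gibbs variational principle, and it shows that $h^\eta\ge0$. Differentiation gives the second formula and $\nabla^2h^\eta(y)=I/\eta-{\rm Cov}(\pi_y)/\eta^2$. The Brascamp–Lieb inequality gives ${\rm Cov}(\pi_y)\preceq(\mu+1/\eta)^{-1}I$, also when $\mu=0$. The remaining claims follow. ∎

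## Appendix B: Proofs of Section 4

**Proof of Lemma 6.** The function $\frac ntf(Au)$ is $8\sqrt n/t$-Lipschitz, and $h$ is its convolution with $N(0,r^2I)$. Hence $h$ is $8\sqrt n/(tr)$-smooth. The quadratic term adds at most $4$, so in both cases the smoothness is below $\sigma/\sqrt n$. The gradient of the quadratic is known, so it remains to construct the oracle for $h$.

Put $D=rA$ and $x=Au$. Draw $Z$, and query $\Pi_{\mathcal B}(x+DZ)$ and $0$. Let $Y$ be the difference of the two answers, clipped to $[-b,b]$. Draw a sign $\varsigma\in\{\pm1\}$ with conditional mean $Y/b$, and set
$$G=b\,\varsigma Z+D\nabla\psi(x+DZ).$$
By the sub-Gaussian tail bound, clipping changes the conditional mean by at most $n^{-2}$. So $b\,\mathbb E[\varsigma\mid Z]$ is within $\bar\delta$ of $f(\Pi_{\mathcal B}(x+DZ))-f(0)$. Gaussian integration by parts then gives $\|\mathbb EG-D\nabla f_D(x)\|\le\bar\delta$.

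The density of $\varsigma Z$ is at most twice the standard Gaussian density, so its relative entropy is at most $\log2$. By Talagrand's transportation inequality, $\varsigma Z$ can be coupled with a standard Gaussian $Z'$ so that $\mathbb E\|\varsigma Z-Z'\|^2\le2\log2$. Consequently
$$\mathbb E\|G-D\nabla f_D(x)-bZ'\|^2\le\big(b\sqrt{2\log2}+7\|D\|\big)^2\le2b^2.$$
Since $\nabla h(u)=\frac n{tr}D\nabla f_D(x)$, the oracle returns $\frac n{tr}G$. ∎

**Proof of Lemma 7.** (a) An exact gradient step contracts distances by $1-\tau\mu$, and projection is nonexpansive. With $d_i=\|u_i-u_i'\|$, we have conditionally on the past
$$\mathbb Ed_{i+1}^2\le\big((1-\tau\mu)d_i+\tau\beta\big)^2+\tau^2v\le(1-\tau\mu)d_i^2+\tau\beta^2/\mu+\tau^2v.$$
Iterating gives the claim.

(b) Let $g=\nabla h(u_i)$, and let $\bar e$ be the conditional mean of $e_i$. By smoothness and $\tau\le1/M$,
$$\mathbb Eh(u_{i+1})-h(u_i)\le-\tau\langle g,g+\bar e\rangle+\tfrac\tau2\|g+\bar e\|^2+\tfrac{M\tau^2}2v\le-\tfrac\tau2\|g\|^2+\tfrac\tau2(\beta^2+M\tau v).$$
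Use $\|g\|^2\ge2\mu(h(u_i)-\min h)$ and iterate.

(c) The answers have second moment at most $4\sigma^2n$. Start at the center and telescope the squared distance to a minimizer in the ball. With step $\tau$, the expected average error is at most $R^2/(2\tau N)+2\tau\sigma^2n+2R\beta$. Optimizing over $\tau$ gives the claim. ∎

**Proof of Theorem 1.** The potential of $\pi_y$ is $1/\eta$-strongly convex and $M$-smooth with $M=2\sigma/\sqrt n$, and $\tau\le1/M$. The vectors $p_i=-\tau\sigma Z'+\sqrt{2\tau-\tau^2\sigma^2}\,Z$ are independent with law $N(0,2\tau I)$.

Let $u_i'$ be the exact unadjusted Langevin chain started at $y$ and driven by the $p_i$. Dalalyan (2017, Theorem 1) shows that, for $\tau\le2/(M+1/\eta)$, its law after $N$ steps is within $\mathsf d_2$-distance
$$(1-\tau/\eta)^N\,\mathsf d_2(\delta_y,\pi_y)+1.82\,M\eta\sqrt{\tau n}$$
of $\pi_y$. Strong convexity gives $\mathsf d_2(\delta_y,\pi_y)\le\eta L+\sqrt{n\eta}$, so this bound is at most $\sqrt\eta/\kappa+6\eta/\kappa$.

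Lemma 7(a), with $e_i=\xi$ and $v=2\sigma^2$, gives $(\mathbb E\|u_N-u_N'\|^2)^{1/2}\le\eta\beta+2\sqrt\eta/\kappa$. The triangle inequality finishes the proof. ∎

## Appendix C: Proofs of Section 5

Let $x_0$ minimize $f_{2A}$. Then $f_{2A}(x_0)\le9\Delta$ and $\|x_0\|\le5.5$.

**Proof of Lemma 8.** Let $\mathcal D=\frac12A^{-1}(\mathcal L_\Delta+x_0)$. For $x\in\mathcal L_\Delta$ we have $f_A(\frac{x+x_0}2)\le\frac12f(x)+\frac12f_{2A}(x_0)\le5\Delta$. Hence $\Psi\le12n$ on $\mathcal D$.

By (R3) and Sudakov's inequality, $\mathcal D$ is covered by at most $e^k$ balls of radius $Cwn/\sqrt k$. One of them meets $\mathcal D$ in a set $\mathcal D'$ with ${\sf vol}(T\mathcal D')\ge e^{-k}{\sf vol}(T\mathcal D)$. Choose a random $X'\in\mathcal D'$ such that $TX'$ is uniform on $T\mathcal D'$, for example by taking preimages of least norm. Let $X\sim\pi_c$ be independent of $X'$, and put
$$\theta=\frac k{2n},\qquad Y=(1-\theta)X+\theta X'.$$

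Write $H$ for differential entropy and ${\rm Var}\,Y=\mathbb E\|Y-\mathbb EY\|^2$. Define
$$\mathcal G(Y)=\mathbb E\Psi(Y)+\frac{{\rm Var}\,Y}{2s}-H(Y)+\frac n2\log(2\pi s).$$
By Lemma 2, $\mathcal G(Y)\ge\Psi^s(\mathbb EY)\ge\min\Psi^s$ and $\mathcal G(X)\le\Psi^s(c)$. Thus $\mathcal G(Y)\ge\mathcal G(X)-n/\lambda$.

We also have $\mathbb E\Psi(Y)\le\mathbb E\Psi(X)+12\theta n$ and ${\rm Var}\,Y\le{\rm Var}\,X+C\theta^2w^2n^2/k$. Since $s=w^2$ and $n/\lambda\le k$, it follows that $H(Y)-H(X)\le Ck$. The mutual information therefore satisfies
$$I(X';Y)=H(Y)-H(X)-n\log(1-\theta)\le Ck.$$

In the other direction, $H(TY)\ge H(\theta TX')$, and $(1-\theta)TX$ has covariance at most $I$. Data processing gives
$$I(X';Y)\ge H(TY)-H\big((1-\theta)TX\big)\ge k\log\theta+\log{\sf vol}(T\mathcal D')-\tfrac k2\log(2\pi e).$$
Hence ${\sf vol}(T\mathcal D)^{1/k}\le C/\theta$, which is the claim. ∎

**Proof of Theorem 2.** By Theorem 1 and (6), $\mathsf d_2(\hat\pi_c,\pi_c)\le\log^{-2}n$ for every $c$.

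*Step 1 (The center).* The first loop is the iteration of Lemma 7(b) for $\Psi^s$, with
$$\tau=\lambda^{-2},\qquad M=1/s,\qquad\mu=1/(2s\lambda).$$
The gradient error has mean of norm at most $1/s$. Its second moment is at most $4n/s$, because ${\rm Cov}(\pi_c)\preceq sI$. Initially $\Psi^s(0)\le\mathbb E\Psi(\sqrt sZ)\le n^2$. Using $\lambda^2\le n$, we get
$$\mathbb E\Psi^s(c)-\min\Psi^s\le\frac1n+\frac\lambda s+\frac{4n}{s\lambda}\le\frac{6n}{s\lambda}.$$
So the hypothesis of Lemma 8 holds with probability at least $1-6/s$.

Testing Lemma 2 at $y=A^{-1}x_0$ with the measure $N(y,I)$ gives $\min\Psi^s\le27n+\frac n2\log s$. On the event above, $X\sim\pi_c$ therefore satisfies
$$\mathbb Ef(AX)\le\frac\Delta n\mathbb E\Psi(X)\le\frac\Delta n\Psi^s(c)\le\Delta_1:=\Delta\log n. \tag{9}$$

*Step 2 (The covariance).* Couple each sample with an exact one, and let $\bar\Sigma$ be the matrix formed from the exact samples. Their differences are centered and log-concave. By Adamczak et al. (2010), $N\ge Cn$ such samples give $\frac12\Sigma\preceq\bar\Sigma\preceq\frac32\Sigma$ with probability at least $1-e^{-\sqrt n/C}$.

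By Markov's inequality, with probability at least $1-2\log^{-4}n$ the normalized differences have mean squared coupling error at most $1$. In that case $|(v^\top\hat\Sigma v)^{1/2}-(v^\top\bar\Sigma v)^{1/2}|\le\|v\|$ for all $v$, and so
$$\tfrac14\Sigma\preceq\hat\Sigma+I\preceq3(\Sigma+I). \tag{10}$$
We assume these events from now on.

The Brascamp–Lieb inequality gives $Q^2:=A\Sigma A\preceq I/n$. Together with (10), this proves (R1) for $A_+$.

*Step 3 (Property (R2)).* Let $\bar x=\mathbb EAX$ and $\mathcal M=\mathcal L_{2\Delta_1}-\bar x$. Since $f(\bar x)\le\Delta_1$, convexity gives $f(\bar x+v)\ge\Delta_1\|v\|_{\mathcal M}$ whenever $\|v\|_{\mathcal M}\ge1$. By (9), $\mathbb E\|AX-\bar x\|_{\mathcal M}\le2$. Lemma 4 then gives $\mathbb E\|QZ\|_{\mathcal M}\le C\log n$.

The Lipschitz constant of a gauge is at most $\sqrt{2\pi}$ times its Gaussian mean. By Gaussian concentration, $\theta QZ\in\mathcal M$ with probability at least $1-n^{-4}$, where $\theta=1/(C\log^{3/2}n)$. On the complementary event we use $f(\bar x+\theta QZ)\le\Delta_1+4\|QZ\|$. It follows that $m(\theta Q)\le3\Delta_1$.

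By (10), $(2A_+)^2\preceq12\ell^{-2}(Q^2+A^2)+\frac{\Delta^2}nI$. Hence (4) gives
$$m(2A_+)\le\tfrac12m(7Q/\ell)+\tfrac12m(7A/\ell)+4\Delta\le\frac{C\Delta\log^{5/2}n}\ell+4\Delta\le\frac{9\Delta}2.$$

*Step 4 (Property (R3)).* Let $\mathcal K=A_+^{-1}\mathcal L_\Delta$, and let $P$ be an orthogonal projection of rank $k$.

- If $k\ge n/\lambda$, then (10) shows that $T=\frac1{2\ell}PA_+^{-1}A$ satisfies $T\Sigma T^\top\preceq I$. By Lemma 8, the volume radius of $P\mathcal K$ is at most $C\ell n/\sqrt k$.
- If $k<n/\lambda$, the same bound holds because $\mathcal K$ lies in a ball of radius $3\sqrt{n\lambda}\le3n/\sqrt k$.

Lemma 5 now gives $\omega(\mathcal K)\le C\ell n\log^2n\le wn$. Since $\mathcal L_{\Delta/2}\subset\mathcal L_\Delta$, this proves (R3).

*Step 5 (Queries).* The algorithm draws $\mathcal O^*(n+\lambda^3)$ samples. In Algorithm 1 we may take $L=8\sqrt n/\Delta+4\|c\|$. Lemma 7(b) and strong convexity bound $\mathbb E\|c\|^2$ by a polynomial in $n$ at every iteration. Each sample therefore costs $\mathcal O^*(\sigma^2)$ queries in expectation. ∎

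## Appendix D: Proofs of Section 6

Write $u^*=A^{-1}x^*$, which lies in $\mathcal C$.

**Proof of Lemma 9.** Let $\Gamma(Z)=\max_{x\in\mathcal L_\Delta}\langle Z,A^{-1}(x-x^*)\rangle\ge0$. Its mean is at most $wn$ by (R3), and its Lipschitz constant is at most $2.5\sqrt{n\lambda}\le n$. Thus $\Gamma\le2wn$ outside an event of probability $e^{-w^2/2}$.

Substitute $v=(u+u_0)/2\in\mathcal C$ and discard a term of mean zero:
$$\Phi_\nu(0)\le\mathbb E\max_{v\in\mathcal C}\big\{2\nu\langle Z,v-u^*\rangle-\Psi(v)\big\}.$$
Put $q=\max\{1,\Psi(v)/n\}$. Then $f(Av)\le q\Delta$, so $x^*+(Av-x^*)/q\in\mathcal L_\Delta$. Hence $\langle Z,v-u^*\rangle\le q\Gamma(Z)$.

When $\Gamma\le2wn$, the expression in braces is at most $qn-\Psi(v)\le n$. It is always at most $R\|Z\|$, so the exceptional event contributes less than $n$. ∎

**Proof of Lemma 10.** Fix a vector $U'$. Let $X_j$ be the last iterate of projected stochastic gradient descent for $\mathcal R-\langle U',\cdot\rangle$ on $\mathcal C$. The run starts at $0$, has step $\tau_j=2^{-j}\sigma^{-2}$, and lasts $\lceil C\lambda\log n/\tau_j\rceil$ steps.

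Apply Lemma 7(a) with $p_i=0$, the constant sequence $u'_i=\nabla\mathcal R^*(U')$, and $v=\sigma^2n$. By (6), for $0\le j\le J:=2\log_2\lambda$,
$$\mathbb E\|X_j-\nabla\mathcal R^*(U')\|^2\le1+16\lambda^2\beta^2+4\cdot2^{-j}\lambda n\le C2^{-j}\lambda n. \tag{11}$$

One replicate draws $U'=U+\nu Z$ and independent $B_j\sim{\rm Bernoulli}(2^{-j})$. It returns
$$X_0+\sum_{j=1}^J2^jB_j(X_j-X_{j-1}),$$
performing only the runs that are needed. Its mean is $\mathbb EX_J$, so its squared bias is at most $Cn/\lambda$ by (11). Its second moment is at most $C(J+1)^2\lambda n$, again by (11). Its expected cost is $\mathcal O^*(\lambda\sigma^2)$.

Let $\hat x$ be the average of $(J+1)^2\lambda$ independent replicates. ∎

**Proof of Theorem 3.**

*Step 1 (A comparator).* Put $r=\rho/\Delta$ and $u^\circ=(1-\frac r2)u^*+\frac r2u_0\in\mathcal C$. By convexity and (7),
$$f_{rA}(Au^\circ)\le\tfrac r2f_{2A}(Au_0)\le C\rho,\qquad f_A\Big(A\frac{u^\circ+u_0}2\Big)\le\tfrac12f(Au^\circ)+\tfrac12f_{2A}(Au_0)\le C\Delta.$$
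Also $\|Au_0\|,\|Au^\circ\|\le C$. Hence $V(u^\circ)\le Cn$ and $\mathcal R(u^\circ)\le Cn$.

Test Lemma 2 with $N(u^\circ,\rho^2I)$. Since $V$ is $8\sqrt n/\rho$-Lipschitz,
$$W(u^\circ)\le V(u^\circ)+8n+n\log(\Delta/\rho)\le Cn\log n.$$

Let $S_t=a_1+\dots+a_t$. Then $\alpha_t=a_t/S_t$, $\lambda a_t^2/S_t\le2\gamma/\lambda$, and $S_\lambda\ge\gamma/2$. Define
$$E_t=\Phi_{\nu_t}(U_t)-\langle U_t,u^\circ\rangle+\mathcal R(u^\circ)\ge0,\qquad P_t=S_tW(z_t)+E_t.$$
We have $\nu_0\le2\gamma=1/(4w)$, so Lemma 9 gives $P_0\le Cn$.

*Step 2 (One accelerated step).* Fix $t$ and abbreviate
$$\phi=\Phi_{\nu_t},\quad a=a_t,\quad U=U_{t-1},\quad U^+=U_t,\quad x=\nabla\phi(U),\quad x^+=\nabla\phi(U^+),\quad g=\nabla W(y).$$
Put $\tilde z=(1-\alpha_t)z_{t-1}+\alpha_tx^+$, so that $\tilde z-y=\alpha_t(x^+-\hat x)$. Bound $W(\tilde z)$ by smoothness at $y$. The tangent plane at $y$ lies below $W$ at $z_{t-1}$ and at $u^\circ$, and therefore
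$$S_tW(\tilde z)\le S_{t-1}W(z_{t-1})+aW(u^\circ)+a\langle g,x^+-u^\circ\rangle+\frac{2\gamma}\lambda\big(\|x^+-x\|^2+\|x-\hat x\|^2\big). \tag{12}$$

Condition on everything up to the choice of $y$, and couple $X$ with an exact sample $\tilde X\sim\pi_y$. Then
$$\lambda(y-X)=g+\chi+e,\qquad\chi=\lambda(\mathbb E\tilde X-\tilde X),\qquad e=\lambda(\tilde X-X).$$
Theorem 1, (8) and $\lambda^2\le n$ give $\mathbb E\|e\|\le\beta_V+12\sqrt\lambda\le13\sqrt{n/\lambda}$. Hence $2R\,\mathbb E\|e\|\le Cn$.

Let
$$D=\phi(U)-\phi(U^+)-\langle x^+,U-U^+\rangle.$$
Since $\phi$ is convex and $4\lambda$-smooth, $D\ge\|x^+-x\|^2/(8\lambda)$. The tangent plane of $\phi$ at $U^+$ gives
$$\phi(U-2a\chi)\ge\phi(U)-D-2a\langle\chi,x^+\rangle.$$
Combining this with $ag=U-U^+-a\chi-ae$, we obtain
$$a\langle g,x^+-u^\circ\rangle\le\frac{\phi(U)+\phi(U-2a\chi)}2-\phi(U^+)-\langle U-U^+,u^\circ\rangle-\frac D2+a\langle\chi,u^\circ\rangle+2Ra\|e\|. \tag{13}$$

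Because $\gamma\le1/32$, the term $-D/2$ absorbs the term $\frac{2\gamma}\lambda\|x^+-x\|^2$ in (12). The vector $\chi$ has conditional mean zero. Lemma 3 and the identity $\nu_{t-1}^2=\nu_t^2+4\lambda a^2$ give
$$\phi(U)\le\mathbb E\phi(U-2a\chi)\le\mathbb E\phi(U+2a\sqrt\lambda Z)=\Phi_{\nu_{t-1}}(U).$$
Finally, $\mathbb E\|x-\hat x\|^2\le Cn$ by Lemma 10. Substituting (13) into (12) and taking expectations yields
$$\mathbb E\big[S_tW(\tilde z)+E_t\big]\le\mathbb EP_{t-1}+Ca_tn\log n+Cn/\lambda. \tag{14}$$

*Step 3 (The error in $\hat x^+$).* Write $z_t=\tilde z+\alpha_t\zeta$, where $\zeta=\hat x^+-x^+$. Since $W$ is nonnegative and $\lambda$-smooth, $\|\nabla W\|^2\le2\lambda W$. Conditionally on everything before $\hat x^+$ is computed, Lemma 10 gives
$$\mathbb EW(z_t)\le W(\tilde z)+\alpha_t\sqrt{2\lambda W(\tilde z)}\,\|\mathbb E\zeta\|+\frac{\lambda\alpha_t^2}2\mathbb E\|\zeta\|^2\le\Big(1+\frac1\lambda\Big)W(\tilde z)+C\lambda\alpha_t^2n.$$
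We have $S_t\lambda\alpha_t^2\le2\gamma/\lambda$ and $E_t\ge0$. Together with (14), this gives
$$\mathbb EP_t\le\Big(1+\frac1\lambda\Big)\big(\mathbb EP_{t-1}+Ca_tn\log n+Cn/\lambda\big).$$
After $\lambda$ steps, $\mathbb EP_\lambda\le C(n+S_\lambda n\log n)$. Dividing by $S_\lambda\ge1/(16w)$ proves the theorem. ∎

## Appendix E: Proofs of Section 7

**Proof of Theorem 4.** Suppose first that $\epsilon\ge n^{-1/4}$, so that the minimum equals $n^2\epsilon^{-4}$. This case is the method of Flaxman et al. (2005). Apply Lemmas 6 and 7(c) with $A=I/\sqrt n$, $t=\epsilon$, $r=\epsilon/8$, $R=\sqrt n$ and $N=\lceil64\sigma^2\rceil$. The error in $h$ is at most $n/2$, and $f_{rA}\le f+\epsilon/2$. This gives (2) with $\mathcal O^*(n^2\epsilon^{-4})$ queries.

Now let $\epsilon<n^{-1/4}$, so that (3) is within a factor of $2$ of the minimum. Put $\rho=\epsilon/\log^{20}n$, which satisfies (5). Let $\Delta$ be the smallest admissible level, so that $\Delta_0\le\Delta<2\Delta_0$. One trial has four stages.

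1. Starting from $I/\sqrt n$, run at most $\log n$ epochs of Algorithm 2. By Theorem 2, we obtain a $\Delta$-rounding with probability at least $0.99$.
2. Find $u_0$ satisfying (7). This succeeds with probability at least $0.99$.
3. Run Algorithm 3. By Theorem 3 and Markov's inequality, $W(z_\lambda)\le w^2n/2$ with probability at least $0.99$.
4. Apply Lemma 7(c) to $V$ on the ball of radius $w\sqrt n$ about $z_\lambda$, with $N=\lceil\sigma_V^2\rceil$. Call the result $\hat u$.

To analyze the last stage, let $\bar u$ be the mean of $\pi_{z_\lambda}$. By Lemma 2 and Jensen's inequality,
$$V(\bar u)\le W(z_\lambda),\qquad\|\bar u-z_\lambda\|^2=\lambda^{-2}\|\nabla W(z_\lambda)\|^2\le2W(z_\lambda)\le w^2n.$$
So the ball contains $\bar u$. The expected error in Stage 4 is at most $4wn$, and hence $V(\hat u)\le w^2n$ with probability at least $0.99$. In that case
$$f(\Pi_{\mathcal B}A\hat u)\le\frac\rho nV(\hat u)\le w^2\rho\le\epsilon/4.$$

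The expected number of queries, counted up to the end of the first unsuccessful epoch or stage, is
$$\mathcal O^*\big(n^3\Delta^{-2}+n^2\Delta^{-8}+n^2\Delta^2\rho^{-4}\big)=\mathcal O^*\big(n^{5/2}\epsilon^{-2}+n^2\epsilon^{-16/5}\big).$$
We stop a trial once it exceeds ten times this bound. It still succeeds with probability at least $0.8$.

Run $\lceil C\log n\rceil$ independent trials. Evaluate each resulting point $\lceil C\epsilon^{-2}\log n\rceil$ times, and return the one with the smallest average. With probability at least $1-1/n$, its error is at most $\epsilon/2+2\delta$. Its error never exceeds $2$, so (2) follows. Each query is accompanied by polynomially many arithmetic operations. ∎
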